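\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newcommand\Z{\mathbb Z}
\newcommand\R{\mathbb R}
\newcommand{\g}{\gamma}
\newcommand{\cX}{\mathcal X}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diag}{diag}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\title[Averaging biLipschitz maps]{Averaging biLipschitz maps, Tukia-type theorems\\ and quasi-isometric rigidity of Heintze groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a Tukia-type theorem for the parabolic boundary of an arbitrary Heintze group: a uniform quasisimilarity group that is cocompact on distinct pairs is biLipschitz conjugate to a group of similarities. The main step shows that the mean of a suitable random biLipschitz map between two such boundaries is an isomorphism. As a consequence, quasi-isometric purely real Heintze groups are isomorphic, and every locally compact group quasi-isometric to a focal hyperbolic group is commable to it.
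\end{abstract}

\maketitle

\section{Introduction}\label{intro}

By a theorem of Tukia \cite{T}, a uniformly quasiconformal group of a round sphere that is cocompact on distinct triples becomes conformal after a quasiconformal change of coordinates. Dymarz and Xie \cite{DX} obtained an analogue for the boundaries of the negatively curved groups $\R^n\rtimes_A\R$, assuming that $A$ is diagonalizable over the complex numbers and that the acting group is locally compact and amenable. Their tool was Day's fixed point theorem. Dymarz, Fisher and Xie later treated Carnot groups \cite{DFX1}, and then Carnot-by-Carnot groups and products of Carnot groups \cite{DFX2}. The general case is recorded as open in \cite{DFX1}. The purpose of this paper is to settle it, for all negatively curved homogeneous spaces.

A \emph{Heintze pair} $(N,D)$ consists of a simply connected nilpotent Lie group $N$ and a derivation $D$ of its Lie algebra whose eigenvalues have positive real parts. The pair is \emph{purely real} if the eigenvalues are real. Removing the imaginary semisimple part of $D$ gives a purely real pair $(N,\bar D)$. An \emph{isomorphism} of pairs is an isomorphism of groups that intertwines the derivations. The \emph{Heintze groups} $S=N\rtimes_D\R$ model all homogeneous manifolds of negative curvature \cite{H}. The ideal boundary of $S$ is $N\cup\{\infty\}$, and $N$ carries a left invariant quasi-metric $d_D$, unique up to biLipschitz equivalence, that is multiplied by $e^t$ under $e^{tD}$. We call such quasi-metrics \emph{homogeneous}; see Section \ref{pairs}.

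A bijection $F$ is an \emph{$(M,C)$-quasisimilarity} if it multiplies each distance by a factor in $[C/M,CM]$, and a \emph{similarity} if one can take $M=1$. A group of quasisimilarities is \emph{uniform} if a single $M$ works for all of its elements.

\begin{theorem}\label{tukia}
For every Heintze pair $(N,D)$ there is a homogeneous quasi-metric $d_0$ of $(N,\bar D)$ with the following property. If $\Gamma$ is a uniform quasisimilarity group of $(N,d_D)$ whose action on distinct pairs of points is cocompact, then there is a biLipschitz map $f:(N,d_D)\to(N,d_0)$ such that $f\Gamma f^{-1}$ consists of affine similarities of $(N,d_0)$.
\end{theorem}

We prove this in Section \ref{groups}. It rests on the next theorem, which is proved in Section \ref{bilip}.

\begin{theorem}\label{iso}
Let $(N,D)$ and $(N',D')$ be purely real Heintze pairs. If there is a biLipschitz bijection $(N,d_D)\to(N',d_{D'})$, then the two pairs are isomorphic.
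\end{theorem}

Dymarz and Xie ask in which cases amenability and cocompactness can be removed from their theorem. Theorem \ref{tukia} always removes the first. For the spaces they consider, we determine exactly when the second can be removed as well.

\begin{theorem}\label{sharp}
Let $A$ be a real $n\times n$ matrix that is diagonalizable over the complex numbers and whose eigenvalues have positive real parts. The following are equivalent:
\begin{enumerate}
\item every uniform quasisimilarity group of $(\R^n,d_A)$ is biLipschitz conjugate to a group of similarities of $(\R^n,d_{\bar A})$;
\item $\bar A$ has $n$ distinct eigenvalues.
\end{enumerate}
\end{theorem}

\noindent{\bf Remarks.}
\begin{enumerate}
\item In Theorem \ref{tukia} the derivation may have Jordan blocks, and $\Gamma$ is not assumed to be locally compact or amenable. For $N=\R^n$ and $\bar D$ diagonal, $d_0$ can be taken to be the metric used in \cite{DX}. So the theorem contains \cite[Theorem 1.2]{DX}.
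\item The proof uses only that every point of $N$ is a limit point of $\Gamma$. This holds when almost every point is a radial limit point, which is the hypothesis of \cite[Theorem 1.2]{DFX2}. That theorem is therefore covered too, without the amenability it assumes in one case.
\item The theorem of \cite{DX} on model filiform groups has no cocompactness hypothesis and is not contained in our results. We do not determine the nonabelian $N$ for which cocompactness can be dropped.
\end{enumerate}

\subsection{Day's theorem and averaging}
We use the following form of Day's result.

\medskip
\noindent{\bf Theorem} (Day \cite{Day}). \emph{A separately continuous affine action of an amenable locally compact group on a nonempty compact convex subset of a locally convex space has a fixed point.}
\medskip

In \cite{DX} and \cite{DFX2} this is applied to spaces of shear maps, after other arguments have put the group into a normal form. We apply it to probability measures instead. The solvable group $S$ acts on the compact space of $L$-biLipschitz maps $F:N\to N'$ fixing the identity, by moving the base point and rescaling. So it preserves an ergodic probability measure $\mu$. We show that, in exponential coordinates,
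\[
\phi(g)=\int F(g)\,d\mu(F)
\]
is an isomorphism of Heintze pairs.

\medskip
\noindent{\bf Example.} Suppose that $N'$ has step at most two, and put $F_g(h)=F(g)^{-1}F(gh)$. Since $\mu$ is invariant under $F\mapsto F_g$,
\[
\phi(gh)-\phi(g)\phi(h)=\frac12\int\big[F(g)-\phi(g),\,F_g(h)-\phi(h)\big]\,d\mu(F).
\]
When $N'$ is abelian the right side vanishes. In general the difficulty is that the fluctuations of $F$ need not disappear under rescaling: consider $F(x,y)=(x+w(y),y)$ on $\R^2$, with $D=\diag(1,2)$ and $w$ a $\frac12$-H\"older Weierstrass function. We will compute the mean in stages, in such a way that the fluctuations removed at each stage lie in an abelian ideal.
\medskip

Several ingredients have precedents. Invariant measures on spaces of normalized quasi-isometries were used by Shalom \cite{Sh}, and averages of cocycles between nilpotent groups by Austin \cite{A}. Measures invariant under magnification appear in Furstenberg's work on fractals \cite{Fu}. That the shear parts of biLipschitz maps are forced into the center of an ideal was shown in \cite{DFX2} in the Carnot-by-Carnot case.

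\subsection{Applications}
Section \ref{app} contains three applications. The first is the quasi-isometric classification of negatively curved homogeneous spaces.

\medskip
\noindent{\bf Theorem \ref{class}.} \emph{Two purely real Heintze groups are quasi-isometric if and only if they are isomorphic.}
\medskip

This was a well known conjecture; see \cite{C} and \cite[Conjecture H3]{KLN}. It was known for groups of Carnot type \cite{P,CP}, for abelian $N$ \cite{X}, and within the class of Carnot and Carnot-by-Carnot groups \cite{DFX2}. Further invariants and low dimensional cases appear in \cite{CPS,KLN}.

Next, Theorem \ref{qa} makes every cobounded quasi-action on a purely real Heintze group isometric for one fixed left invariant metric. Finally, Theorem \ref{focal} proves the main conjecture of Cornulier's survey \cite{C} on focal hyperbolic groups, including those modelled on millefeuille spaces.

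\section{Cocycles and conditional expectations}\label{cocycles}

This section contains the ergodic theory that we need. BiLipschitz maps enter in Section \ref{bilip}.

\subsection{Heintze pairs}\label{pairs}
We identify $N$ with its Lie algebra through the exponential map. Thus $N$ is a vector space, the product $xy$ is given by the Baker--Campbell--Hausdorff (BCH) formula, the identity is $0$, and $x^n=nx$. Put $\delta_t=e^{tD}$. An ideal $K$ is \emph{invariant} if $DK\subset K$. It is then a normal subgroup of $S=N\rtimes_D\R$, its cosets are $xK=x+K$, and $N/K$ with the induced derivation is again a Heintze pair (possibly trivial).

A \emph{gauge} is a continuous function $\|\cdot\|:N\to[0,\infty)$ that vanishes only at $0$ and satisfies $\|x^{-1}\|=\|x\|$ and $\|\delta_tx\|=e^t\|x\|$. For a suitable Euclidean norm $|\cdot|$, every nonzero orbit of $(\delta_t)$ crosses the unit sphere exactly once. Hence gauges exist, are proper, and any two of them are comparable. The homogeneous quasi-metrics are the functions $d(x,y)=\|x^{-1}y\|$. They satisfy $d(x,z)\le Q\max\{d(x,y),d(y,z)\}$ for some $Q\geq 2$. By repeated halving, with $\kappa=\log_2Q$,
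\begin{equation}\label{chain}
d(x_0,x_m)\le Q\,m^\kappa\max_i d(x_{i},x_{i+1}).
\end{equation}
A bounded group of automorphisms commuting with $D$ changes a gauge by a bounded factor. Applying this to $e^{t(D-\bar D)}$ shows that $d_D$ and $d_{\bar D}$ are comparable. \emph{We therefore assume from now on that the given pairs are purely real.} This assumption is used through the following consequence of the Jordan normal form.

\begin{lemma}\label{linear}
Let $T$ be an endomorphism of a finite dimensional real vector space, with only real eigenvalues. If $\{e^{nT}v:n\in\Z\}$ is bounded, then $Tv=0$.
\end{lemma}

\subsection{Homogeneous cocycles}
Let $S$ act continuously on the right on a compact metrizable space $X$, preserving an ergodic probability measure $\mu$. For a function $u$ on $X$, and for $g\in N$ and $t\in\R$, write
\[
(\pi_gu)(x)=u(x\cdot g),\qquad(\sigma_tu)(x)=u(x\cdot\delta_t).
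\]
Then $\sigma_t\pi_g\sigma_{-t}=\pi_{\delta_tg}$. Functions that agree almost everywhere are identified.

We recall Mautner's argument. If $u\in L^2$ and $\sigma_tu=u$ for one $t>0$, then
\[
\|\pi_gu-u\|_2=\|\pi_{\delta_{-nt}g}u-u\|_2\to0\qquad(n\to\infty),
\]
so $u$ is $N$-invariant. In particular, a function fixed by every $\sigma_t$ is constant.

For an invariant ideal $K$ of $N$, let $E_K$ be the conditional expectation onto the $K$-invariant functions. It commutes with every $\pi_g$ and $\sigma_t$, because $K$ is normal in $S$. We apply it to vector valued functions coordinatewise.

Let $(N',D')$ be a second pair, with dilations $\delta'_t$. The set $L^\infty(X,N')$ is both a Banach space and a group under pointwise multiplication. A \emph{homogeneous cocycle} is a norm continuous map $c:N\to L^\infty(X,N')$ such that
\begin{equation}\label{coc}
c(gh)=c(g)\,\pi_gc(h),\qquad c(\delta_tg)=\delta'_t\,\sigma_tc(g).
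\end{equation}
Reducing $c$ modulo an invariant ideal of $N'$ gives another homogeneous cocycle.

\begin{lemma}\label{const}
Let $c$ be a homogeneous cocycle and $K$ an invariant ideal of $N$. The following are equivalent:
\begin{enumerate}
\item[(a)] $c(k)$ is a constant function for every $k\in K$;
\item[(b)] $c(g)$ is a $K$-invariant function for every $g\in N$.
\end{enumerate}
When they hold, $\phi=c|_K$ is a homomorphism $K\to N'$ with $\phi D=D'\phi$, and
\begin{equation}\label{conj}
c(g)^{-1}\phi(k)\,c(g)=\phi(g^{-1}kg)\qquad(g\in N,\ k\in K).
\end{equation}
\end{lemma}

\begin{proof}
Assume (a). By \eqref{coc}, $\phi$ is a continuous homomorphism that intertwines the dilations. In particular it is linear. Expanding $c$ on both sides of $kg=g(g^{-1}kg)$ gives
\[
\pi_kc(g)=\phi(k)^{-1}c(g)\,\phi(g^{-1}kg).
\]
Fix $g$. The right side is a polynomial in $k$ with coefficients in $L^\infty(X,N')$, while the left side has constant norm. A bounded polynomial is constant, so $\pi_kc(g)=c(g)$. This gives (b) and \eqref{conj}.

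Assume (b). Then $c(kl)=c(k)c(l)$ for $k,l\in K$. Hence $c(sk)=s\,c(k)$ for rational $s$, and by continuity for real $s$. The formula $k+l=\lim_n((k/n)(l/n))^n$ now shows that $c|_K$ is linear. So $c(k)(x)=\Phi(x)k$, where $\Phi$ is a bounded measurable function from $X$ to the space $\Hom(K,N')$ of linear maps. By \eqref{coc},
\[
\sigma_t\Phi=e^{-tD'}\Phi\, e^{tD}=e^{tT}\Phi,\qquad\text{where }T\Psi=\Psi D-D'\Psi.
\]
The eigenvalues of $T$ are real, and $\{e^{nT}\Phi(x):n\in\Z\}$ is bounded for almost every $x$. By Lemma \ref{linear}, $T\Phi=0$. Thus $\Phi$ is fixed by every $\sigma_t$, and so it is constant.
\end{proof}

The next lemma says that a cocycle can be averaged along an abelian ideal.

\begin{lemma}\label{average}
Let $c$ be a homogeneous cocycle, $K$ an invariant ideal of $N$, and $A$ an abelian ideal of $N'$. Suppose that for every $g\in N$ the reduction of $c(g)$ modulo $A$ is $K$-invariant. Then $g\mapsto E_Kc(g)$ is a homogeneous cocycle. It is congruent to $c$ modulo $A$, and it satisfies the conditions of Lemma \ref{const}.
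\end{lemma}

\begin{proof}
Write $E=E_K$. An iterated bracket with two entries in $A$ vanishes. So for $p,q\in N'$ and $a,b\in A$ the BCH formula gives
\[
(p+a)(q+b)=pq+L_1(p,q)a+L_2(p,q)b,
\]
where $L_1,L_2$ are linear maps depending polynomially on $p,q$.

Let $u,v\in L^\infty(X,N')$ be $K$-invariant modulo $A$. Then $a=u-Eu$ and $b=v-Ev$ take values in $A$, and $Ea=Eb=0$. Use the formula with $p=Eu$ and $q=Ev$. The coefficients $L_i(Eu,Ev)$ are bounded and $K$-invariant, so
\[
E(uv)=(Eu)(Ev).
\]
Taking $u=c(g)$ and $v=\pi_gc(h)$ gives the first identity in \eqref{coc} for $Ec$. The second identity and continuity pass to $Ec$ because $E$ is a linear contraction commuting with $\sigma_t$. Condition (b) of Lemma \ref{const} is clear.
\end{proof}

\subsection{The slowest direction}
Let $Y$ be an eigenvector of $D$, with eigenvalue $\alpha$, and let $K$ be the ideal generated by $Y$. It is invariant.

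\begin{lemma}\label{length}
Let $\beta>0$, and let $\ell:N\to[0,\infty)$ satisfy
\[
\ell(gh)\le\ell(g)+\ell(h),\qquad\ell(g^{-1})=\ell(g),\qquad\ell(\delta_tg)=e^{\beta t}\ell(g).
\]
If $\ell$ vanishes on $\R Y$, then it vanishes on $K$.
\end{lemma}

\begin{proof}
Put $K^0=K$ and $K^{j+1}=[N,K^j]$. We claim that there are constants $R_j$ such that every class in $K^j/K^{j+1}$ has a representative with $\ell\le R_j$. For $j=0$ this holds because $K=\R Y+K^1$.

Assume it for $j$, and fix a basis $X_1,\dots,X_n$ of $N$. A class in $K^{j+1}/K^{j+2}$ has the form $\sum_i[X_i,w_i]$ with $w_i\in K^j$. It depends only on the $w_i$ modulo $K^{j+1}$, so we may take $\ell(w_i)\le R_j$. By the BCH formula the class is represented by $\prod_iX_iw_iX_i^{-1}w_i^{-1}$. On this element $\ell$ is at most $\sum_i(2\ell(X_i)+2R_j)$, which proves the claim.

Since $K^j=0$ for large $j$, it follows that $\ell$ is bounded on $K$. As $\delta_tK=K$, homogeneity forces $\ell=0$ on $K$.
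\end{proof}

The following proposition takes the place of a differentiability theorem.

\begin{prop}\label{slow}
Suppose that every eigenvalue of $D'$ is at least $\alpha$. Then for every homogeneous cocycle $c:N\to L^\infty(X,N')$ and every $k\in K$, the function $c(k)$ is constant.
\end{prop}

\begin{proof}
We use induction on $\dim N'$; there is nothing to prove if $N'=0$. The center of $N'$ contains a line $Z$ spanned by an eigenvector of $D'$, with eigenvalue $\beta\ge\alpha$. By induction and Lemma \ref{const}, each $c(g)$ is $K$-invariant modulo $Z$. By Lemma \ref{average}, $\bar c=E_Kc$ is a homogeneous cocycle and $\bar c(k)$ is constant for $k\in K$.

The difference $z=c-\bar c$ takes values in $Z\cong\R$. Since $Z$ is central,
\[
z(gh)=z(g)+\pi_gz(h),\qquad z(\delta_tg)=e^{\beta t}\sigma_tz(g),\qquad E_Kz(g)=0.
\]
Let $y\in\R Y$ and $t=(\log2)/\alpha$. Then $\delta_ty=y^2$, so
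\[
z(y)+\pi_yz(y)=2^{\beta/\alpha}\sigma_tz(y).
\]
Suppose that $z(y)\ne0$. The functions $z(y)$, $\pi_yz(y)$ and $\sigma_tz(y)$ have the same $L^2$ norm. The triangle inequality and its equality case give $\beta=\alpha$ and $\pi_yz(y)=z(y)$. Therefore $\sigma_tz(y)=z(y)$. By Mautner's argument $z(y)$ is $N$-invariant, so $z(y)=E_Kz(y)=0$, a contradiction.

Thus $\ell(g)=\|z(g)\|_2$ vanishes on $\R Y$. By Lemma \ref{length} it vanishes on $K$, so $c=\bar c$ on $K$.
\end{proof}

\section{BiLipschitz maps of nilpotent groups}\label{bilip}

In this section we prove Theorem \ref{iso}. Fix gauges on $N$ and $N'$. Let $\cX$ be the set of $L$-biLipschitz bijections $F:N\to N'$ with $F(0)=0$, where $L$ is large enough that $\cX$ is nonempty. Give $\cX$ the topology of locally uniform convergence. It is compact and metrizable, by the Arzel\`a--Ascoli theorem applied to the maps and their inverses.

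The group $S$ acts continuously on $\cX$ on the right by
\[
(F\cdot g)(p)=F(g)^{-1}F(gp),\qquad F\cdot\delta_t=\delta'_{-t}\circ F\circ\delta_t.
\]
Since $S$ is solvable, Day's theorem provides an invariant probability measure on $\cX$. An extreme point of the set of such measures is ergodic. Hence Theorem \ref{iso} follows from the next statement.

\begin{theorem}\label{mean}
If $\mu$ is an ergodic $S$-invariant probability measure on $\cX$, then $g\mapsto\int F(g)\,d\mu(F)$ is an isomorphism from $(N,D)$ to $(N',D')$.
\end{theorem}

Fix such a measure $\mu$, and define $c(g)(F)=F(g)$. The identities \eqref{coc} are immediate, and $c$ is norm continuous because $\cX$ is equicontinuous. So $c$ is a homogeneous cocycle. We begin with a standard observation.

\begin{lemma}\label{eigen}
Suppose that $N\neq0$. The smallest eigenvalue $\alpha'$ of $D'$ is at least the smallest eigenvalue $\alpha$ of $D$.
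\end{lemma}

\begin{proof}
Suppose that $\alpha'<\beta<\alpha$. Then $|x|\le C\|x\|^\beta$ for all $x\in N$ with $\|x\|\le1$. Let $Y'$ be an eigenvector for $\alpha'$, let $F\in\cX$, and put $\eta(s)=F^{-1}(sY')$. We have $d(\eta(s),\eta(s+r))=O(|r|^{1/\alpha'})$, so $|\eta(s)^{-1}\eta(s+r)|=o(|r|)$ as $r\to0$. The injective curve $\eta$ thus has zero derivative everywhere, which is absurd.
\end{proof}

\begin{prop}\label{flag}
There are chains of invariant ideals
\[
0=K_0\subset K_1\subset\dots\subset K_r=N,\qquad0=K'_0\subset K'_1\subset\dots\subset K'_r=N'
\]
and isomorphisms $\phi_j:K_j/K_{j-1}\to K'_j/K'_{j-1}$ such that
\[
F(k)K'_{j-1}=\phi_j(kK_{j-1})\qquad\text{for all }k\in K_j\text{ and }F\in\supp\mu.
\]
\end{prop}

\begin{proof}
We use induction on $\dim N$, the case $N=0$ being trivial. Let $K$ be the ideal generated by an eigenvector for the smallest eigenvalue of $D$. By Lemma \ref{eigen}, Proposition \ref{slow} and Lemma \ref{const}, there is a homomorphism $\phi:K\to N'$, intertwining the derivations, such that $F(k)=\phi(k)$ almost surely for each $k\in K$. By continuity, this identity and \eqref{conj} hold for every $F\in\supp\mu$. Since the support is invariant, for such $F$ and all $p\in N$, $k\in K$ we have
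\begin{equation}\label{equiv}
F(pk)=F(p)\phi(k),\qquad F(p)^{-1}\phi(k)F(p)=\phi(p^{-1}kp).
\end{equation}
The map $\phi$ is injective because $F$ is injective. Its image $K'$ is normal because $F$ is surjective. So $K'$ is an invariant ideal. Put $K_1=K$, $K'_1=K'$ and $\phi_1=\phi$.

By \eqref{equiv}, each $F\in\supp\mu$ maps $pK$ onto $F(p)K'$, and so induces a bijection $\bar F:N/K\to N'/K'$. Give $N/K$ the gauge $\|pK\|=\min_{k\in K}\|pk\|$, and similarly for $N'/K'$. The associated quasi-metrics are the distances between cosets, so $\bar F$ is $L$-biLipschitz.

The map $F\mapsto\bar F$ is continuous, and equivariant with respect to $S\to S/K$. It therefore sends $\mu$ to an ergodic invariant measure $\bar\mu$ on the analogue of $\cX$ for the quotients, and it sends $\supp\mu$ into $\supp\bar\mu$. Apply the induction hypothesis to $\bar\mu$ and take preimages of the resulting ideals.
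\end{proof}

\noindent{\bf Proof of Theorem \ref{mean}.}
Put $c_j=E_{K_j}c$. We prove the following by induction on $j$.
\begin{quote}
$(*_j)$\quad $c_j$ is a homogeneous cocycle, and its restriction to $K_j$ consists of constant functions and defines an isomorphism $\psi_j:K_j\to K'_j$.
\end{quote}
The case $j=0$ is trivial. Assume $(*_j)$ for some $j<r$. We examine $c_j(g)$ modulo two different ideals.

First, by Proposition \ref{flag}, the reduction of $c(k)$ modulo $K'_j$ is constant for every $k\in K_{j+1}$. By Lemma \ref{const}, each $c(g)$ is $K_{j+1}$-invariant modulo $K'_j$. It follows that
\begin{equation}\label{cong}
c_j(g)\equiv c_{j+1}(g)\equiv c(g)\pmod{K'_j}.
\end{equation}
In particular, $c_j(g)$ is $K_{j+1}$-invariant modulo $K'_j$.

Second, let $C$ be the centralizer of $K'_j$ in $N'$, which is an ideal. Apply \eqref{conj} to $c_j$, with $k$ running through a basis of $K_j$. It shows that conjugation by $c_j(g)(F)$ induces the same automorphism of $K'_j=\psi_j(K_j)$ for almost every $F$. So $c_j(g)$ is constant modulo $C$.

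Combining the two, $c_j(g)$ is $K_{j+1}$-invariant modulo $C\cap K'_j$. This ideal is the center of $K'_j$, so it is abelian. By Lemma \ref{average}, $c_{j+1}=E_{K_{j+1}}c_j$ is a homogeneous cocycle, and its restriction to $K_{j+1}$ is a homomorphism $\psi_{j+1}:K_{j+1}\to N'$. This homomorphism extends $\psi_j$. By \eqref{cong} it induces $\phi_{j+1}$ on $K_{j+1}/K_j$. Hence it is an isomorphism onto $K'_{j+1}$, and $(*_{j+1})$ holds.

For $j=r$ we get an isomorphism $\psi_r:N\to N'$, which intertwines the derivations by Lemma \ref{const}. Finally, $\psi_r(g)=E_Nc(g)$ is a constant function, so it equals $\int c(g)\,d\mu$.
\qed

\section{Uniform quasisimilarity groups}\label{groups}

In this section we prove Theorems \ref{tukia} and \ref{sharp}. We write $a\asymp b$ when $a/b$ is bounded above and below by positive constants that do not depend on the variable points, group elements or exponents.

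Let $\lambda(h)$ denote the Lipschitz constant of a map $h$. On a uniform quasisimilarity group,
\begin{equation}\label{lam}
d(hp,hq)\asymp\lambda(h)\,d(p,q),\qquad\lambda(gh)\asymp\lambda(g)\lambda(h).
\end{equation}

\subsection{Conjugation to similarities}
Call $q\in N$ a \emph{limit point} of $\Gamma$ if there are $g_n\in\Gamma$ with $\lambda(g_n)\to0$ and $g_n(0)\to q$. The set of limit points is closed, and it does not change if $0$ is replaced by another base point.

If $\Gamma$ is cocompact on distinct pairs, then every $q$ is a limit point. To see this, choose $q_n\to q$ with $q_n\neq q$, and choose $g_n$ so that $g_n^{-1}(q,q_n)$ stays in a compact set of distinct pairs. Then apply \eqref{lam}.

The next proposition belongs to the structure theory of groups with a compacting automorphism \cite{HS,CCMT}. We give a direct proof, since we need the conjugacy to be biLipschitz. Write $\Aut(N,D)$ for the group of automorphisms of a pair.

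\begin{prop}\label{structure}
Let $\Gamma$ be a uniform quasisimilarity group of $(N,d_D)$ for which every point is a limit point. Then there are a purely real Heintze pair $(U,B)$, a compact subgroup $O_1\subset\Aut(U,B)$ and a biLipschitz bijection $\omega:(U,d_B)\to(N,d_D)$ such that
\[
\omega^{-1}\Gamma\omega\subset U\rtimes(e^{\R B}\times O_1).
\]
\end{prop}

\begin{proof}
Let $H$ be the closure of $\Gamma$ in $\Homeo(N)$, with the compact-open topology. It is a uniform quasisimilarity group. By \eqref{lam} and Arzel\`a--Ascoli, a subset of $H$ is relatively compact exactly when $\lambda(h)$, $\lambda(h)^{-1}$ and $\|h(0)\|$ are bounded on it. In particular $H$ is locally compact and second countable.

\smallskip
\emph{Step 1: $H$ is a transitive Lie group.}
Choose $\g\in\Gamma$ with $\lambda(\g)<1/Q$. It maps a large closed ball into itself, and the iterated images of this ball shrink to a fixed point. After conjugating by a translation we may assume that $\g(0)=0$. The function $n\mapsto\log\lambda(\g^n)$ is a quasimorphism of $\Z$, so $\lambda(\g^n)\asymp\rho^n$ for some $\rho\in(0,1)$ and all $n\in\Z$.

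Given $q\in N$, take $g_n\in\Gamma$ with $g_n(0)\to q$, and integers $m_n$ with $\lambda(g_n\g^{m_n})\asymp1$. A subsequence of $g_n\g^{m_n}$ converges to an element of $H$ sending $0$ to $q$. So $H$ is transitive. A second countable locally compact group acting faithfully and transitively on a connected manifold is a Lie group \cite[\S6.3]{MZ}. Hence $H$ is a Lie group and $N=H/P$, where $P$ is the stabilizer of $0$. Let $\mathfrak h$ and $\mathfrak p$ be their Lie algebras.

We record three facts about $P$.
\begin{enumerate}
\item[(i)] $\langle\g\rangle$ is cocompact in $P$.
\item[(ii)] For $k\in P$, the set $\{\g^nk\g^{-n}:n\in\Z\}$ is relatively compact.
\item[(iii)] The adjoint representation of $H$ is faithful on $P$.
\end{enumerate}
The first two follow from the compactness criterion. For the third, an element of $P$ in the kernel commutes with the identity component of $H$. That component is transitive on $N$, so the element acts trivially.

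\smallskip
\emph{Step 2: a simply transitive normal subgroup.}
Write $\mathfrak h=\mathfrak u\oplus\mathfrak w$, where $\mathfrak u$ and $\mathfrak w$ correspond to the eigenvalues of $\Ad\g$ of modulus $<1$ and $\ge1$. Then $\mathfrak u$ is a nilpotent subalgebra. Let $U=\exp\mathfrak u$ be the corresponding connected Lie subgroup.

We claim that $\mathfrak w\subset\mathfrak p$. Let $v\in\mathfrak w$ and $v_n=(\Ad\g)^{-n}v$ for $n\geq0$. There are positive integers $m_n\ge|v_n|$ that grow at most polynomially. For $0\le s\le1$ we have $\lambda(\exp sv_n)\asymp\lambda(\exp sv)$, and this is bounded. As $v_n/m_n$ is also bounded, consecutive points of the sequence $\exp(iv_n/m_n)(0)$, $0\le i\le m_n$, are at uniformly bounded distance. By \eqref{chain},
\[
\|\exp(v)(0)\|=\|\g^n\exp(v_n)(0)\|=O(\rho^nm_n^\kappa)\longrightarrow0.
\]
So $\exp v\in P$ for all $v\in\mathfrak w$, which proves the claim.

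It follows that $\mathfrak h=\mathfrak u+\mathfrak p$, so the orbit $U(0)$ is open. It is also $\g$-invariant, and hence it is all of $N$.

Let $k\in U\cap P$. Under conjugation by $\Ad\g$, the forward orbit of $\Ad k-I$ tends to $0$, and by (ii) its backward orbit is bounded. So $\Ad k=I$, and $k=1$ by (iii). Thus the orbit map $\omega:U\to N$, $\omega(u)=u(0)$, is a homeomorphism, and $U$ is simply connected.

For $k\in P$ and $v\in\mathfrak u$, (ii) gives
\[
(\Ad\g)^n(\Ad k)v=\Ad(\g^nk\g^{-n})(\Ad\g)^nv\to0.
\]
So $P$ normalizes $U$. Let $\iota:P\to\Aut(U)$ be the conjugation action. Then $H=UP$ and $\omega^{-1}H\omega=U\rtimes\iota(P)$.

\smallskip
\emph{Step 3: the dilations.}
Put $T=\iota(\g)$. The real Jordan decomposition in the algebraic group $\Aut(\mathfrak u)$ gives $T=T_0\,e^{(\log\rho)B}$. Here $T_0$ generates a bounded group, and $B$ is a derivation with positive real eigenvalues that commutes with $T_0$.

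For $k\in P$, (ii) shows that $e^{n(\log\rho)\ad B}\iota(k)$ is bounded for $n\in\Z$. By Lemma \ref{linear}, $\iota(k)$ commutes with $B$. Hence
\[
k\mapsto e^{-\tau(k)B}\iota(k),\qquad\text{where }\tau(k)=\frac{\log|\det\iota(k)|}{\tr B},
\]
is a continuous homomorphism $P\to\Aut(U,B)$. It sends $\g$ to $T_0$, so by (i) its image has compact closure $O_1$. Thus $\iota(P)\subset e^{\R B}\times O_1$.

It remains to show that $\omega$ is biLipschitz. Fix a gauge $\|\cdot\|_B$ on $U$. For $u\in U\setminus\{1\}$ and $n\in\Z$,
\[
\|T^nu\|_B\asymp\rho^n\|u\|_B,\qquad\|\omega(T^nu)\|=\|\g^n\omega(u)\|\asymp\rho^n\|\omega(u)\|.
\]
Some power of $T$ moves $u$ into a fixed compact subset of $U\setminus\{1\}$. Therefore $\|\omega(u)\|\asymp\|u\|_B$. Also $\lambda(u)\asymp\lambda(\g^nu\g^{-n})$ and $\g^nu\g^{-n}\to1$, so $\lambda(u)\asymp1$ on $U$. We conclude that
\[
d(\omega(u),\omega(u'))\asymp\|\omega(u^{-1}u')\|\asymp d_B(u,u').\qedhere
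\]
\end{proof}

\noindent{\bf Proof of Theorem \ref{tukia}.}
As explained in Section \ref{pairs}, we may assume that $D=\bar D$. The real algebraic group $\Aut(N,D)$ has finitely many components. So it has a maximal compact subgroup $O$ that contains a conjugate of every compact subgroup. Put
\[
d_0(p,q)=\max_{k\in O}d_D(kp,kq).
\]
This is a homogeneous quasi-metric, and it is a metric if $d_D$ is one. The group $N\rtimes(e^{\R D}\times O)$ acts on $(N,d_0)$ by affine similarities.

Take $(U,B)$, $O_1$ and $\omega$ from Proposition \ref{structure}. By Theorem \ref{iso} there is an isomorphism $\phi:(U,B)\to(N,D)$, and any such isomorphism is biLipschitz. After composing $\phi$ with an element of $\Aut(N,D)$ we may assume that $\phi O_1\phi^{-1}\subset O$. Then $f=\phi\circ\omega^{-1}$ is biLipschitz and
\begin{equation}\label{target}
f\Gamma f^{-1}\subset N\rtimes(e^{\R D}\times O).
\end{equation}
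This proves the theorem.
\qed

\subsection{Groups that are not cocompact}
Let $A$ be diagonal, with distinct eigenvalues $\alpha_1<\dots<\alpha_r$ and Euclidean eigenspaces $V_1,\dots,V_r$. We take
\[
d_A(x,y)=\max_i|x_i-y_i|^{1/\alpha_i}.
\]
The metric of \cite{DX} is a power of this one, which makes no difference below. Note that $d_A$ is invariant under the maximal compact subgroup $\prod_i\mathrm O(V_i)$ of $\Aut(\R^n,A)$.

We use three known results.
\begin{enumerate}
\item[(K1)] Every biLipschitz bijection of $(\R^n,d_A)$ is \emph{triangular}, that is, its $i$-th component $f_i$ depends only on $x_i,\dots,x_r$ \cite[Proposition 4]{D1}.
\item[(K2)] Every uniform quasisimilarity group of $\R$ is conjugate to a group of affine maps \cite{Hi,FM}. In particular it is metabelian.
\item[(K3)] There is a continuous one parameter group $(g_t)$ of uniformly biLipschitz maps of the Euclidean plane, one of whose orbits is a snowflake curve that is not locally rectifiable \cite{T2}.
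\end{enumerate}
Let $F$ be an $(M,C)$-quasisimilarity. Applying (K1) to $F$ and $F^{-1}$ shows that, with the later variables fixed, $x_i\mapsto f_i(x)$ is an $(M^{\alpha_i},C^{\alpha_i})$-quasisimilarity of $V_i$.

\medskip
\noindent{\bf Proof of Theorem \ref{sharp}.}
We may assume that $A=\bar A$ is diagonal.

Suppose first that $\dim V_i\ge2$ for some $i$. Let $G_t$ act by $g_t$ on a plane in $V_i$ and trivially on the remaining coordinates. These maps are uniformly biLipschitz for $d_A$. Assume that $F$ is biLipschitz and that every $FG_tF^{-1}$ is a similarity. Since they form a uniformly biLipschitz group, these similarities are isometries.

Put $\varphi(x_i)=f_i(x_i,0,\dots,0)$, a biLipschitz map of $V_i$. Then $\varphi\,(G_t|_{V_i})\,\varphi^{-1}$ is the $i$-th component of $FG_tF^{-1}$ with the later variables fixed. So it is a Euclidean isometry. A continuous one parameter group of Euclidean isometries has smooth orbits, and this contradicts (K3). Thus (1) implies (2).

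Now suppose that every $V_i$ is a line, and let $\Gamma$ be a uniform quasisimilarity group. Let $\Gamma_i$ be the subgroup of elements that leave the coordinates $x_{i+1},\dots,x_n$ unchanged. For each value of these coordinates, $\Gamma_i$ acts on $V_i$ by uniform quasisimilarities. The common kernel of these actions is $\Gamma_{i-1}$. By (K2), $\Gamma_i/\Gamma_{i-1}$ is metabelian. Hence $\Gamma$ is solvable, and so it is amenable as a discrete group.

It follows that the quasimorphism $\log\lambda$ is at bounded distance from a homomorphism $\tau:\Gamma\to\R$. Let $\epsilon_i(\g)$ be $1$ or $-1$ according as the $i$-th component of $\g$ increases or decreases with $x_i$. By continuity this does not depend on the other variables. Then
\[
\Lambda_\g=\diag\big(\epsilon_1(\g)e^{\alpha_1\tau(\g)},\dots,\epsilon_n(\g)e^{\alpha_n\tau(\g)}\big)
\]
defines a homomorphism from $\Gamma$ to the similarities. The formula
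\[
F\cdot\g=\Lambda_\g^{-1}\big(F\circ\g-F(\g(0))\big)
\]
defines a right action of $\Gamma$ by continuous linear operators on the space of continuous maps $\R^n\to\R^n$ fixing $0$, with the topology of locally uniform convergence.

For some $L$, the orbit of the identity map lies in the set of triangular maps $F$ that fix $0$ and satisfy
\[
|f_i(x)-f_i(y)|\le L\,d_A(x,y)^{\alpha_i},\qquad f_i(x+se_i)-f_i(x)\ge s/L\quad(s>0),
\]
where $e_i$ is the unit vector in $V_i$. This set is compact and convex. By Day's theorem, the closed convex hull of the orbit contains a fixed point $F$. Thus $F\circ\g=\Lambda_\g F+F(\g(0))$ for all $\g\in\Gamma$.

The map $F$ is Lipschitz. It is bijective, as one sees by solving for $x_n,\dots,x_1$ in turn. Moreover
\[
|x_i-y_i|\le L\,|f_i(x)-f_i(y)|+L^2\max_{j>i}|x_j-y_j|^{\alpha_i/\alpha_j},
\]
so $F^{-1}$ is Lipschitz by downward induction on $i$. Therefore $F$ is a biLipschitz conjugacy from $\Gamma$ to a group of similarities.
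\qed

\section{Applications to quasi-isometric rigidity}\label{app}

Here we transfer Theorems \ref{tukia} and \ref{iso} from the boundary to the Heintze group itself. Lie groups carry left invariant Riemannian metrics, and compactly generated groups carry word metrics.

A purely real pair is of \emph{Carnot type} if the eigenspace for the smallest eigenvalue generates the Lie algebra. We rely on the following results about purely real Heintze groups $S=N\rtimes_D\R$ and $S'=N'\rtimes_{D'}\R$.
\begin{enumerate}
\item[(B1)] If $S$ and $S'$ are quasi-isometric, then $(N,d_{sD})$ and $(N',d_{s'D'})$ are biLipschitz equivalent for some $s,s'>0$. This is \cite[Proposition 1.5]{KLN}, which combines results of Pansu \cite{P}, Carrasco Piaggio \cite{CP} and Le Donne--Xie \cite{LX}.
\item[(B2)] If $S$ is not of Carnot type, then the boundary map of every self quasi-isometry of $S$ fixes $\infty$ and is an $(M,C)$-quasisimilarity of $N$, where $M$ depends only on $S$ and the quasi-isometry constants. This is proved in \cite{CP}; the uniformity of $M$ is \cite[Lemma 3.5]{LX}.
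\item[(B3)] If $S$ is of Carnot type, then there is a left invariant Riemannian metric $g_0$ on $S$ such that every cobounded quasi-action on $S$ is quasi-conjugate to an isometric action on $(S,g_0)$. This is \cite[Corollary 1.2]{DFX1}; for the hyperbolic plane see \cite{Ma}.
\end{enumerate}

\subsection{Classification of Heintze groups}

\begin{theorem}\label{class}
Two purely real Heintze groups are quasi-isometric if and only if they are isomorphic.
\end{theorem}

\begin{proof}
Suppose that $S$ and $S'$ are quasi-isometric. By (B1) and Theorem \ref{iso}, the pairs $(N,sD)$ and $(N',s'D')$ are isomorphic for some $s,s'>0$. Rescaling the derivation does not change the isomorphism type of the semidirect product, so $S\cong S'$. The converse is clear.
\end{proof}

Every Heintze group is isometric to a purely real one for suitable left invariant metrics; see \cite[Proposition H1]{KLN}. So two negatively curved homogeneous manifolds are quasi-isometric exactly when the associated purely real Heintze groups are isomorphic. In that case the manifolds are biLipschitz diffeomorphic.

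\subsection{Groups quasi-isometric to a Heintze group}

\begin{theorem}\label{qa}
Every purely real Heintze group $S$ has a left invariant Riemannian metric $g_0$ with the following properties.
\begin{enumerate}
\item Every cobounded quasi-action of a group on $S$ is quasi-conjugate to an isometric action on $(S,g_0)$.
\item Every compactly generated locally compact group $G$ quasi-isometric to $S$ is, modulo a compact normal subgroup, isomorphic to a closed cocompact subgroup of $\Isom(S,g_0)$.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) By (B3) we may assume that $S$ is not of Carnot type. The group $O$ in \eqref{target} acts on $S$ by the automorphisms $(p,t)\mapsto(kp,t)$. Choose $g_0$ to be left invariant and $O$-invariant. Then $S\rtimes O$ acts isometrically on $(S,g_0)$, and its boundary action on $N$ is that of $N\rtimes(e^{\R D}\times O)$.

By (B2), a quasi-action of a group $\Gamma$ on $S$ induces an action on $N$ by uniform quasisimilarities. The quasi-isometry associated with $\g\in\Gamma$ sends the identity of $S$ to within uniformly bounded distance of $(\g(0),\log\lambda(\g))$. So coboundedness implies that every point of $N$ is a limit point. The proof of Theorem \ref{tukia} gives a biLipschitz map $f$ satisfying \eqref{target}, and hence an isometric action of $\Gamma$ on $(S,g_0)$.

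The map $(p,t)\mapsto(f(p),t)$ is a quasi-isometry of $S$ with boundary map $f$. It conjugates the given quasi-action to one having the same boundary maps as this isometric action. By stability of quasi-geodesics, quasi-isometries of $S$ with given constants and equal boundary maps are uniformly close. This proves (1).

(2) Use a quasi-isometry to transport the left action of $G$ on itself to a cobounded quasi-action on $S$. Part (1) gives a homomorphism $G\to\Isom(S,g_0)$ whose orbit maps are quasi-isometries. It is continuous, because the hyperbolic group $G$ acts continuously on its boundary and $\Isom(S,g_0)$ embeds topologically in $\Homeo(\partial S)$. It is therefore proper, with cocompact image.
\end{proof}

\subsection{Focal hyperbolic groups}
A locally compact group is \emph{focal} if it is non-elementary hyperbolic and amenable. Equivalently, it is non-elementary hyperbolic and fixes a boundary point. \emph{Commability} is the equivalence relation on locally compact groups generated by continuous proper homomorphisms with cocompact image. The following is the main conjecture of \cite{C}.

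\begin{theorem}\label{focal}
Let $G$ be a focal hyperbolic group. A compactly generated locally compact group $G'$ is quasi-isometric to $G$ if and only if it is commable to $G$.
\end{theorem}

\begin{proof}
Commable groups are quasi-isometric. For the converse we use the division of focal groups into connected, totally disconnected and mixed type, together with Cornulier's reductions \cite[\S\S19.1, 19.5, 19.6]{C}. The totally disconnected type is already known, by \cite{C} and Carette \cite{Ca}.

If $G$ is of connected type, then it is commable to a purely real Heintze group $S$. By Theorem \ref{qa}, both $G'$ and $S$ are commable to $\Isom(S,g_0)$.

If $G$ is of mixed type, then its boundary has a unique cut point. So $G'$ fixes a boundary point, and it is also focal of mixed type. Every such group is commable to a model group $S[\varpi,q]$, determined by a purely real Heintze group $S$, a real number $\varpi>0$ and an integer $q$ that is not a proper power. By work of Cornulier, Cornulier--Tessera and Dymarz \cite{D2}, collected in \cite{C}, the quasi-isometry class of $S[\varpi,q]$ determines $\varpi$, $q$ and the quasi-isometry class of $S$. By Theorem \ref{class} it determines $S$ up to isomorphism. Hence $G$ and $G'$ are commable to the same model group.
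\end{proof}

\end{document}
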